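\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\F}{\mathsf{F}}
\newcommand{\tauH}{\tau_{\mathrm{H}}}
\newcommand{\tauI}{\tau_{\mathrm{I}}}
\newcommand{\tauM}{\tau_{\mathrm{M}}}
\newcommand{\mir}[1]{\overline{#1}}
\newcommand{\Ftop}{\F^{\mathrm{top}}}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Int}{Int}

\begin{document}

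\title[On the independence of the tau invariants]{On the independence of the tau invariants\\ in instanton and monopole Floer theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ghosh, Li, and Wong identify the two definitions of \emph{tau} within instanton Floer theory, and within monopole Floer theory. We determine the relationship between the two theories: every pair of integers $(a,b)$ occurs as the instanton and monopole \emph{tau} invariants of a topologically slice knot of genus $\max(|a|,|b|)$. In particular, the instanton invariant is not the mod-$2$ Ozsv\'ath--Szab\'o invariant. The same argument shows that the Ozsv\'ath--Szab\'o invariant depends on the coefficient field, and determines all the ways in which it can do so.
\end{abstract}

\maketitle

\section{Introduction}

Floer homology assigns to a knot $K\subset S^3$ five concordance invariants that go by the name \emph{tau}. The first is due to Ozsv\'ath and Szab\'o \cite{OS}. It can be defined over any field $k$; we write it as $\tauH(K;k)$, and as $\tauH(K)$ when $k=\Ftwo$. Li \cite{LiKnot} extracts $\tauI$ and $\tauM$ from the \emph{minus} flavors of instanton and monopole knot homology, which are defined over $\C$ and over the mod-$2$ Novikov field respectively. Baldwin and Sivek \cite{BSconc} extract $\tauI^\sharp$ from surgery cobordism maps, and their definition has a monopole counterpart $\tauM^\sharp$. The main theorem of Ghosh, Li, and Wong \cite{GLW}, together with its consequence for Heegaard Floer theory, reduces these five invariants to two:
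\begin{equation}\label{eq:GLW}
\tauI=\tauI^\sharp,\qquad\qquad \tauM=\tauM^\sharp=\tauH.
\end{equation}

The identity that would complete this picture is $\tauI=\tauM$. It holds for all quasipositive knots and all homogeneous knots \cite{BSconc,GLW}, and two recent preprints bear on the general case. The first \cite{Iso}, which follows work of Baldwin, Li, Sivek, and Ye \cite{BLSY}, identifies sutured instanton homology with sutured Heegaard Floer homology. Since \emph{tau} can be read off from the ranks of sutured homology groups, this leads to $\tauI=\tauH(\,\cdot\,;\Q)$, and turns the problem into the question of whether $\tauH$ depends on the field. The second \cite{Tor} constructs knots whose integral knot Floer homology has torsion. Torsion is necessary for such a dependence, but it is not sufficient, as the knots $K\mathbin{\sharp}\mir K$ show. Rasmussen's invariant is known to depend on the field (see \cite{LZ}), but to our knowledge no knot was known on which two of the \emph{tau} invariants differ.

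Our main theorem shows that the missing identity is false. In fact, \eqref{eq:GLW} and the genus bound are the only constraints on the five invariants:

\begin{theorem}\label{thm:main}
For all $a,b\in\Z$, there is a knot $K\subset S^3$ with Alexander polynomial $1$ such that
\[
\tauI(K)=\tauI^\sharp(K)=a,\qquad \tauM(K)=\tauM^\sharp(K)=\tauH(K)=b,\qquad g(K)=g_4(K)=\max(|a|,|b|).
\]
\end{theorem}

The proof sees nothing of a Floer theory except a few formal properties and the characteristic of its coefficient field. It therefore applies to all characteristics at once:

\begin{theorem}\label{thm:fields}
Let $t\colon\{0,2,3,5,7,\dots\}\to\Z$ be a function on the set of characteristics such that $t(p)=t(0)$ for all but finitely many primes $p$. Then there is a knot $K\subset S^3$ with Alexander polynomial $1$ and $g(K)=g_4(K)=\max|t|$ such that
\[
\tauI(K)=t(0),\qquad \tauM(K)=t(2),\qquad \tauH(K;k)=t(\operatorname{char}k)\quad\text{for every field }k.
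\]
\end{theorem}

Both theorems are sharp. The genus cannot be lowered, because each invariant is bounded in absolute value by $g_4$. The hypothesis on $t$ is necessary, because $\tauH(K;k)$ is determined by the ranks over $k$ of finitely many integer matrices. Neither proof uses \cite{Iso}, \cite{BLSY}, or \cite{Tor}.

Applying Theorem~\ref{thm:fields} to the indicator function of each prime, we obtain:

\begin{corollary}
The homomorphisms $\tauH(\,\cdot\,;k)$, as $k$ ranges over the prime fields, are linearly independent, even on topologically slice knots. The differences $\tauH(\,\cdot\,;\mathbb F_p)-\tauH(\,\cdot\,;\Q)$ split off a $\Z^\infty$-summand of the smooth concordance group that is generated by genus-$1$ knots with Alexander polynomial $1$. \qed
\end{corollary}

\subsection*{Conventions}
A \emph{theory} is one of the following: sutured instanton homology over $\C$, sutured monopole homology over the mod-$2$ Novikov field, or sutured Heegaard Floer homology over some field. We call the first two the \emph{gauge theories}. Given a theory, $k$ denotes its field, $\tau$ its \emph{tau} invariant, and $\F(M,\gamma)$ or $\F(M)$ the homology that it assigns to $(-M,-\gamma)$. Maps are defined, and said to be equal, up to multiplication by a unit; this does not affect kernels or images. Every manifold, knot, and contact structure that we construct is \emph{independent of the theory}. We write $B$ for the $3$-ball with one suture, so that $\F(B)\cong k$.

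\subsection{Strategy}
Let $S\subset S^3$ be a connected, oriented surface, presented as a disk with bands, and let $M_S$ be its exterior, with suture $\partial S$. The meridian of each band meets the suture twice, and attaching contact $2$-handles along all of these meridians turns $M_S$ into $B$. This gives a contact gluing map
\[
\phi_S\colon\F(M_S)\to\F(B)\cong k.
\]
Up to isomorphism, every gluing map to $\F(B)$ has this form, and such maps are detected by \emph{tau}:

\begin{proposition}\label{prop:seifert}
If $S$ is a Seifert surface of a knot $K$, then $\tau(K)=g(S)$ if and only if $\phi_S\neq0$.
\end{proposition}

It therefore suffices to find a gluing map that detects the characteristic:

\begin{proposition}\label{prop:char}
For each $n\geq1$, there are a sutured handlebody $H_n\subset B$ and a contact structure on its complement such that, in every theory, the gluing map $\F(H_n)\to\F(B)$ is nonzero if and only if $n\neq0$ in $k$.
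\end{proposition}

The main step in the proof is to show that every gluing map in a large class becomes a \emph{single} bypass map after it is composed with a surjection and an injection. By the bypass exact triangle, the images of maps in this class are then closed under sums and intersections. The homology of a solid torus with eight sutures contains a projective frame made of such images. Von Staudt's ruler construction of the integers produces from this frame the point $[1:n:0]$, whose second coordinate vanishes exactly when $n=0$ in $k$.

\subsection{Examples}
Start with the plumbing of two unknotted, untwisted annuli. Tie a copy of a knot $J$ into each of its two bands, in either direction, keeping both framings equal to $0$. Call the boundary $D(J)$. This knot has genus at most $1$ and Alexander polynomial $1$.

\begin{proposition}\label{prop:double}
In every theory, $\tau(D(J))=\sgn\tau(J)$.
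\end{proposition}

For $\tauH$ over $\Ftwo$, this is a case of a theorem of Levine \cite{Levine}, which extends Hedden's formula for Whitehead doubles \cite{Hedden}. The knots in our theorems are connected sums of knots $D(J)$. For instance, one such genus-$1$ knot has $\tauI=1$ and $\tauM=-1$.

\subsection{Future work}
Our construction of the companions $J$ is finite but wasteful, and we do not exhibit a diagram of one.

\begin{question}
What is the smallest crossing number of a knot with $\tauI\neq\tauM$? Can such a knot be fibered?
\end{question}

\subsection{Organization}
Section~\ref{sec:prelim} collects the results that we quote. We study kernels and images of gluing maps in Section~\ref{sec:kernels}, and prove Proposition~\ref{prop:char} in Section~\ref{sec:char}. In Section~\ref{sec:tau}, we return to knots and prove Theorem~\ref{thm:main}. Section~\ref{sec:HF} verifies the required properties of Heegaard Floer theory over an arbitrary field, and is needed only for Theorem~\ref{thm:fields}.

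\section{Preliminaries}\label{sec:prelim}

\subsection{Gluing maps and bypasses}
All sutured manifolds are balanced and connected, with connected boundary. Suppose that $(M,\gamma)$ lies in the interior of $(M',\gamma')$, and that $\xi$ is a contact structure on $Z=M'\setminus\Int M$ whose boundary is convex with dividing set $\gamma\cup\gamma'$. There is then a \emph{gluing map} $\Phi_\xi\colon\F(M,\gamma)\to\F(M',\gamma')$.

A \emph{site} is a disk in $\partial M$ that meets $\gamma$ in three parallel arcs. Attaching a bypass along an arc that crosses all three of them rotates this chord diagram by one-sixth of a turn, in a direction fixed by the orientation of $\partial M$. Repeating this gives sutures $\gamma=\gamma_0$, $\gamma_1$, $\gamma_2$, and then $\gamma_0$ again. We use two properties.

\begin{enumerate}
\item[(G1)] Gluing maps are invariant under isotopy of $\xi$, natural under diffeomorphisms, and compatible with composition. An invariant collar induces the identity, and a contact $1$-handle induces an isomorphism.
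\item[(G2)] The bypass maps at a site form an exact triangle
\[
\F(M,\gamma_0)\to\F(M,\gamma_1)\to\F(M,\gamma_2)\to\F(M,\gamma_0).
\]
\end{enumerate}
In the gauge theories, (G1) is due to Li \cite{LiGlue}, building on the contact handle maps of Baldwin and Sivek \cite{BSmono,BSinst}, and (G2) is \cite[Section~5]{BSmono} and \cite[Section~4]{BStref}. In these theories, the map for a contact $2$-handle is by definition the cobordism map for surface-framed surgery on a push-off of the attaching curve, followed by the inverse of a $1$-handle map. Heegaard Floer theory is treated in Section~\ref{sec:HF}.

An irreducible sutured manifold that is not taut has $\F=0$ \cite{Ju06,KM}. Consequently, $\Phi_\xi=0$ if $M$ is a handlebody and $\xi$ is overtwisted. Indeed, $\Phi_\xi$ then factors through the non-taut handlebody obtained by joining $M$ to a convex neighborhood of an overtwisted disk with a contact $1$-handle.

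\subsection{Contact topology}
We need four standard facts.
\begin{enumerate}
\item[(C1)] A contact ball with convex boundary is overtwisted if its dividing set is disconnected. If the dividing set is connected, there is a unique tight structure \cite{El}. A bypass attached to a tight ball is trivial, and so yields a tight ball, whenever the new dividing set is connected \cite{Honda}.
\item[(C2)] The manifold $(Z,\xi)$ is obtained from an invariant collar of $\partial M$ by attaching contact $1$-handles, and then contact $2$-handles along disjoint curves; see \cite[Section~4]{HKM} and \cite[Section~3]{JZ}. The $2$-handles are standard neighborhoods of their cocores, which form a Legendrian tangle with ends on $\gamma'$.
\item[(C3)] Stabilizing a Legendrian arc changes its exterior by attaching a bypass, at a site contained in a small neighborhood of a meridian.
\item[(C4)] Two Legendrian tangles that are smoothly isotopic relative to their ends have stabilizations that are Legendrian isotopic relative to their ends.
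\end{enumerate}
The bypasses in (C3) are the ones used to define the \emph{minus} flavors \cite{EVZ,LiKnot}; the attaching arc winds once around the meridian, and has both ends on one of the two sutures. Fact (C4) is the theorem of Fuchs and Tabachnikov \cite[Theorem~4.4]{FT}, which holds in any contact $3$-manifold \cite[Section~4]{DG}. Both facts are usually stated for knots, but they are local. A stabilization takes place in a short segment of a standard neighborhood, and an isotopy of tangles is a sequence of moves that each alter one strand inside a Darboux ball.

\subsection{The tau invariants}
In every theory, $\tau$ is a concordance homomorphism that ignores the orientation of the knot and satisfies $|\tau|\leq g_4$ and $\tau(T_{2,2g+1})=g$ \cite{OS,GLW}.

Now fix a gauge theory. Let $S^3(K)$ be the exterior of $K$, let $\Gamma_n$ be a pair of sutures of slope $-n$, and let
\[
C_{h,n}\colon\F(S^3(K),\Gamma_n)\to\F(B)
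\]
be the map for a contact $2$-handle attached along a meridian. For large odd $n$, a minimal-genus Seifert surface $S$ induces a grading on $\F(S^3(K),\Gamma_n)$. Its top summand, which we denote by $\Ftop(K)$, is the part of the \emph{minus} homology in Alexander grading $g(S)$. We use two results from \cite{GLW}.
\begin{enumerate}
\item[(T1)] $\tau(K)=g(S)$ if and only if $C_{h,n}$ is nonzero on $\Ftop(K)$, for $n$ large and odd.
\item[(T2)] For every $n\in\Z$, the map $C_{h,n}$ is nonzero if and only if $n>-2\tau(K)$.
\end{enumerate}
The first holds because $\tau(K)$ is the largest Alexander grading on which the limit of the maps $C_{h,n}$ is nonzero \cite[Section~3]{GLW}. For the second, \cite[Section~5]{GLW} shows that $\dim\F(S^3(K),\Gamma_n)$ has a unique minimum $n=n_0(K)$, that $C_{h,n}\neq0$ exactly when $n>n_0(K)$, and that $n_0(K)\leq-2\tau(K)$. Since $n_0(\mir K)=-n_0(K)$, equality holds.

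\section{Kernels and images of gluing maps}\label{sec:kernels}

In this section, all sutured manifolds are handlebodies, and we use only (G1) and (G2).

\subsection{Admissible maps}
\begin{definition}
An \emph{expansion} is an inclusion $H\subset\Int H'$, with a contact structure on the complement as above, such that the complement is topologically a collar of $\partial H$ with $1$-handles attached. An \emph{admissible map} is a composition of gluing maps of expansions and inverses of contact $1$-handle maps.
\end{definition}

An admissible map is specified by geometric data, and so it is defined in all theories at once. We call it injective or surjective if it is so in every theory.

\begin{lemma}\label{lem:normal}
Every admissible map is a gluing map. Moreover, it can be written as $C_1^{-1}\circ\Phi\circ C_0$, where $C_0$ and $C_1$ are compositions of contact $1$-handle maps and $\Phi$ is the gluing map of a contact structure on a collar.
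\end{lemma}

\begin{proof}
Let $C\colon\F(H)\to\F(H^+)$ be a contact $1$-handle map. Join the feet of the handle by a Legendrian arc in an invariant collar of $\partial H$. This embeds $H^+$ in the union of $H$ and the collar, and by (G1) the resulting gluing map is $C^{-1}$. This proves the first claim.

Next, let $\Phi$ come from an expansion of $H$ with $m\geq1$ handles. Extend the core of one of them through the collar, drag its ends along the connected surface $\partial H$ to the feet of the handle of $H^+$, and make it Legendrian. The union of $H$ and a standard neighborhood of this arc is a copy of $H^+$. Thus $\Phi=\Phi'\circ C$, where $\Phi'$ comes from an expansion with $m-1$ handles.

For an arbitrary expansion map $\Phi$, apply this to $C'\circ\Phi$, where $C'$ is any contact $1$-handle map. We obtain $\Phi\circ C^{-1}=(C')^{-1}\circ\Phi'$. We can therefore move all inverses to the left. What remains on the right is a single expansion, whose handles we split off one at a time.
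\end{proof}

\subsection{Making bypasses disjoint}
A contact structure on a collar is a sequence of bypasses, but their sites usually overlap. We separate them by drilling out a tangle and twisting its sutures, a device that Li and Ye \cite{LY} use to bound the rank of sutured instanton homology.

\begin{lemma}\label{lem:disjoint}
Let $\Phi\colon\F(H)\to\F(H')$ be the gluing map of a contact structure $\xi$ on a collar. There is an injective admissible map $s$ such that
\[
s\circ\Phi=\psi_r\circ\dots\circ\psi_1\circ C,
\]
where $C$ is a composition of contact $1$-handle maps, $r\geq1$, and the $\psi_i$ are bypass maps at pairwise disjoint sites.
\end{lemma}

\begin{proof}
Write $Z=H'\setminus\Int H$, and let $T\subset Z$ be the tangle of cocores from (C2). We may assume that $T$ is nonempty, by inserting a trivial bypass. The exterior $H'\setminus N(T)$ is $H$ with contact $1$-handles attached; let $C$ be the corresponding map.

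Let $Z'\subset Z$ be an invariant collar of $\partial H'$. Since $Z$ is topologically a product, $T$ is smoothly isotopic in $Z$, relative to its ends, to a tangle in $Z'$, which we may take to be Legendrian. By (C4), some stabilization $\widetilde T$ of $T$ is Legendrian isotopic to a tangle $T'\subset Z'$. We may assume that at least one stabilization is used. The isotopy extends to a contact isotopy supported in the interior of $Z$. Hence the gluing maps
\[
\F(H)\to\F(H'\setminus N(\widetilde T))\qquad\text{and}\qquad\F(H)\to\F(H'\setminus N(T')),
\]
both defined by restricting $\xi$, are identified by a diffeomorphism of their targets.

Perform the stabilizations at distinct points of $T$. By (C3), the first map is then $\psi_r\circ\dots\circ\psi_1\circ C$, with the sites lying near disjoint meridians. The second map is $s\circ\Phi$, where $s$ is the gluing map of $Z'\setminus N(T')$. This manifold is diffeomorphic to $Z\setminus N(T)$, which is a collar with $1$-handles attached, so $s$ is admissible. Finally, filling $N(T')$ back in recovers the invariant collar $Z'$. By (G1), $s$ has a left inverse.
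\end{proof}

\subsection{Merging two bypasses}
The next lemma is suggested by the pairing theorem in bordered sutured Floer homology \cite{Zarev}; a related product of bypass maps appears in \cite{GZ}.

\begin{lemma}\label{lem:merge}
Let $\psi_1$ and $\psi_2$ be bypass maps at disjoint sites $D_1,D_2\subset\partial H$. There are a surjective admissible map $\pi$, an injective admissible map $\iota$, and a bypass map $e$ such that
\[
e=\iota\circ\psi_2\circ\psi_1\circ\pi.
\]
The maps $\pi$, $\iota$, and $e$ involve only $D_1\cup D_2$ and a $1$-handle attached along these disks.
\end{lemma}

\begin{proof}
\emph{Step 1: The sutured manifolds.}
Consider the following chord diagrams on six points:
\[
u=(12)(36)(45),\quad v=(14)(23)(56),\quad o=(12)(34)(56),\quad o'=(16)(23)(45).
\]
Let $\rho$ be the rotation $i\mapsto i+1$. Then $\rho u=v$, $\rho v=\rho^{-1}u=(16)(25)(34)$, and $\rho$ interchanges $o$ and $o'$.

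Label the ends of the sutures on $\partial D_1$ by $1,\dots,6$, so that the sutures in $D_1$ are $u$ and a bypass acts by $\rho$. Label those on $\partial D_2$ by $1',\dots,6'$, so that the sutures in $D_2$ are $v$ and a bypass acts by $\rho^{-1}$. There are two ways to do the latter, differing by a half turn. We choose the one for which the boundary arcs $[1,2]$ and $[1',2']$ lie in regions of the same sign. Write $H_{x,y}$ for $H$ with the chord diagram $x$ in $D_1$ and $y$ in $D_2$. Then $\psi_2\circ\psi_1$ is the composition
\[
\F(H_{u,v})\to\F(H_{v,v})\to\F(H_{v,u}).
\]

Attach a $1$-handle $D^2\times[0,1]$ along $D_1$ and $D_2$, so that $i$ is joined to $i'$ by a straight arc. A system of arcs $\sigma$ on the annulus $\partial D^2\times[0,1]$ with these twelve endpoints determines a sutured handlebody $X_\sigma$. The straight arcs at $1,2,3$ form a site, whose three states are
\[
I=\{11',\,22',\,33'\},\qquad P=\{12,\,2'3',\,31'\},\qquad Q=\{23,\,1'2',\,13'\}.
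\]
Around the boundary of this site, the points occur in the order $1,2,3,3',2',1'$, and a bypass advances the middle chord in this direction. Hence bypasses act by $Q\to I\to P\to Q$. The straight arcs at $4,5,6$ form a second site, with states $I,P,Q$ defined by adding $3$ to each label. We specify $\sigma$ by listing the states of the two sites, as in $PI$.

\emph{Step 2: Contact structures on the handle.}
A contact structure on the handle, leading from $H_{x,y}$ to $X_\sigma$, has dividing set
\begin{equation}\label{eq:sphere}
\rho^{-1}x\,\cup\,\sigma\,\cup\,\rho y
\end{equation}
on the boundary sphere of the handle. The shifts by one step come from rounding edges. Their direction is opposite to that of a bypass, since a bypass layer over a disk is tight and so has connected dividing set.

If \eqref{eq:sphere} is connected, let $j(x,\sigma,y)\colon\F(H_{x,y})\to\F(X_\sigma)$ be the gluing map of the unique tight structure. Otherwise, set $j(x,\sigma,y)=0$. By (C1) and (G1), composing a map $j$ of a connected triple with a bypass map in $x$, $\sigma$, or $y$ gives the map $j$ of the new triple. Also, every contact structure on the handle for a disconnected triple induces zero.

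When neither site is in the state $I$, only two arcs of $\sigma$ cross the handle, and $X_\sigma$ is the result of a contact $1$-handle attachment. Cutting along the cocore to identify $x$ and $y$, we find that
\begin{equation}\label{eq:isos}
j(u,PP,v),\qquad j(v,QQ,u),\qquad j(o,PQ,o'),\qquad j(o',QP,o)
\end{equation}
are contact $1$-handle maps, and hence isomorphisms. The following four triples are also connected; we list the points in the order in which the curve \eqref{eq:sphere} visits them.
\[
\begin{array}{ll}
(u,PI,v): & 1,\ 2,\ 5,\ 5',\ 2',\ 3',\ 4',\ 4,\ 3,\ 1',\ 6',\ 6;\\
(u,QI,v): & 1,\ 3',\ 4',\ 4,\ 3,\ 2,\ 5,\ 5',\ 2',\ 1',\ 6',\ 6;\\
(v,QI,v): & 1,\ 3',\ 4',\ 4,\ 5,\ 5',\ 2',\ 1',\ 6',\ 6,\ 3,\ 2;\\
(v,QI,u): & 1,\ 3',\ 2',\ 1',\ 4',\ 4,\ 5,\ 5',\ 6',\ 6,\ 3,\ 2.
\end{array}
\]
On the other hand, $(o,QI,o')$ has a component through the points $2,3$ only, and $(o',QQ,o)$ has a component through the points $5,6$ only.

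\emph{Step 3: The maps.}
Let
\[
e\colon\F(X_{PI})\to\F(X_{QI}),\qquad \pi'\colon\F(X_{PI})\to\F(X_{PP})
\]
be the bypass maps at the first and second sites respectively. Set
\[
\pi=j(u,PP,v)^{-1}\circ\pi',\qquad \iota=j(v,QI,u),\qquad j_0=j(u,PI,v).
\]
Then $\pi\circ j_0$ is the identity. Hence $\pi$ is surjective, and $\F(X_{PI})=\im j_0\oplus\ker\pi$.

The bypass map $\F(X_{QP})\to\F(X_{QQ})$ vanishes, because its composition with the last isomorphism in \eqref{eq:isos} is $j(o',QQ,o)=0$. By (G2), the next map $\F(X_{QQ})\to\F(X_{QI})$ is injective. Its composition with $j(v,QQ,u)$ is $\iota$, so $\iota$ is injective.

It remains to compare $e$ with $\iota\circ\psi_2\circ\psi_1\circ\pi$ on the two summands. On the first, the four connected triples above give
\[
e\circ j_0=j(u,QI,v)=j(v,QI,v)\circ\psi_1=\iota\circ\psi_2\circ\psi_1.
\]
By (G2) and \eqref{eq:isos}, the second summand $\ker\pi$ is the image of the composition
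\[
\F(H_{o,o'})\to\F(X_{PQ})\to\F(X_{PI}).
\]
Following this with $e$ gives a contact structure on the handle for the disconnected triple $(o,QI,o')$. Thus $e$ vanishes on $\ker\pi$.
\end{proof}

\subsection{Constructible subspaces}
\begin{proposition}\label{prop:exact}
For every admissible map $f$, there are admissible maps $h$ and $q$ such that $\ker f=\im h$ and $\im f=\ker q$ in every theory.
\end{proposition}

\begin{proof}
We first find a surjective admissible map $\pi$ and an injective admissible map $\iota$ such that $\iota\circ f\circ\pi$ is a bypass map. By Lemmas~\ref{lem:normal} and~\ref{lem:disjoint}, we may assume that $f=\psi_r\circ\dots\circ\psi_1$, with disjoint sites. If $r\geq2$, apply Lemma~\ref{lem:merge} to $\psi_1$ and $\psi_2$. The remaining bypasses commute with the resulting injection, since they are attached in a different part of the boundary. Hence
\[
\psi_r\circ\dots\circ\psi_3\circ e=\iota'\circ f\circ\pi,
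\]
where $\iota'$ is the injection that the lemma provides once $\psi_3,\dots,\psi_r$ have been performed. The left side consists of $r-1$ bypasses at disjoint sites, and we conclude by induction.

Now let $h'$ and $q'$ be the maps that precede and follow $\iota\circ f\circ\pi$ in its bypass triangle. Then $h=\pi\circ h'$ and $q=q'\circ\iota$ have the required properties.
\end{proof}

Suppose that a subspace of $\F(H)$ is given in each theory. We call this family \emph{constructible} if it is the image of a single admissible map. By Proposition~\ref{prop:exact}, this is equivalent to being the kernel of one.

\begin{corollary}\label{cor:lattice}
Sums and intersections of constructible subspaces of $\F(H)$ are constructible.
\end{corollary}

\begin{proof}
Write the two subspaces as $\im f$ and $\ker g$, and apply Proposition~\ref{prop:exact} to $g\circ f$ to obtain $h$ and $q$. Then $\im f\cap\ker g=\im(f\circ h)$ and $\im f+\ker g=\ker(q\circ g)$.
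\end{proof}

\section{Detecting the characteristic}\label{sec:char}

Let $V_m$ be the solid torus $D^2\times S^1$ with $2m$ sutures of the form $\{\mathrm{pt}\}\times S^1$. Then $V_1$ is $B$ with a contact $1$-handle attached. For $m\geq2$, the bypass triangle at a site that meets three adjacent sutures consists of $V_m$ and two copies of $V_{m-1}$. Therefore
\begin{equation}\label{eq:eight}
\dim\F(V_4)\leq8.
\end{equation}

We describe vectors and covectors for $\F(V_4)$ using the sutured TQFT of Honda, Kazez, and Mati\'c \cite[Section~7]{HKM}; see also \cite{Mathews}. A dividing set on a surface $\Sigma$ determines an $S^1$-invariant contact structure on $\Sigma\times S^1$, and gluing surfaces corresponds to gluing contact manifolds. Write $S^2=D^2\cup D'$, with eight marked points on the equator.

A chord diagram $a$ in $D^2$ gives a contact structure on $V_4$. Removing a Darboux ball, we obtain an admissible map $v_a\colon\F(B)\to\F(V_4)$, which we regard as a vector. Given a chord diagram $b$ in $D'$, remove from $D'$ a small disk centered on one of the chords. The remaining annulus gives an admissible map
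\[
w_b\colon\F(V_4)\to\F(V_1)\cong\F(B).
\]
We have
\begin{equation}\label{eq:pairing}
w_b(v_a)\neq0\iff a\cup b\text{ is connected}.
\end{equation}
Indeed, if $a\cup b$ is connected, the two contact structures combine to the standard tight structure on $V_1$, which is a contact $1$-handle attached to a Darboux ball. Otherwise, a meridian disk of $V_1$ contains a closed dividing curve, and the structure is overtwisted.

\begin{lemma}\label{lem:frame}
In every theory, there are linearly independent vectors $e_1,e_2,e_3\in\F(V_4)$ such that the lines
\[
\spn{e_1},\quad\spn{e_2},\quad\spn{e_3},\quad\spn{e_1+e_2},\quad\spn{e_1+e_3}
\]
are constructible. Moreover, there is an admissible map $w\colon\F(V_4)\to\F(B)$ with $w(e_1)=0$ and $w(e_2)\neq0$.
\end{lemma}

\begin{proof}
Number the four positive arcs of the equator $1,\dots,4$. A chord diagram in either disk corresponds to the noncrossing partition of $\{1,2,3,4\}$ given by its positive regions. The positive region of $a\cup b$ retracts onto a graph with a vertex for each block of $a$, a vertex for each block of $b$, and four edges. The curve $a\cup b$ is connected exactly when this graph is a tree. In particular, $a$ and $b$ must then have five blocks in total.

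Let $[ij]$ be the partition whose only nonsingleton block is $\{i,j\}$, and let $[l]$ be the partition into $\{l\}$ and its complement. For $\{a,b\}=\{[ij],[l]\}$, the graph is a tree if and only if $l\in\{i,j\}$. Let $[\mathrm{d}]$ be the partition into singletons, and $[\mathrm{c}]$ the partition with one block. By \eqref{eq:pairing}, the pairing matrix between the two lists
\[
\begin{array}{rcccccccc}
a={}&[\mathrm d],&[14],&[24],&[34],&[1],&[2],&[3],&[\mathrm c],\\
b={}&[\mathrm c],&[1],&[2],&[3],&[14],&[24],&[34],&[\mathrm d]
\end{array}
\]
is diagonal and invertible. By \eqref{eq:eight}, the vectors $v_a$ and covectors $w_b$ in these lists are dual bases, up to scaling.

The only covectors in the list that are nonzero on $v_{[12]}$ are $w_{[1]}$ and $w_{[2]}$. Hence $v_{[12]}$ is a combination of $v_{[14]}$ and $v_{[24]}$ in which both coefficients are nonzero. The same holds for $v_{[13]}$, with $v_{[14]}$ and $v_{[34]}$. We may therefore choose nonzero multiples $e_i$ of $v_{[i4]}$ so that $\spn{v_{[12]}}=\spn{e_1+e_2}$ and $\spn{v_{[13]}}=\spn{e_1+e_3}$. Take $w=w_{[2]}$.
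\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:char}]
The following identities hold over every field:
\begin{align*}
\spn{e_2-e_3}&=\spn{e_1+e_2,\ e_1+e_3}\cap\spn{e_2,\ e_3},\\
\spn{e_1+ne_2+e_3}&=\spn{e_1+ne_2,\ e_3}\cap\spn{e_1+e_3,\ e_2},\\
\spn{e_1+(n+1)e_2}&=\spn{e_1+ne_2+e_3,\ e_2-e_3}\cap\spn{e_1,\ e_2}.
\end{align*}
By Lemma~\ref{lem:frame}, Corollary~\ref{cor:lattice}, and induction on $n$, the line $\spn{e_1+ne_2}$ is constructible. That is, there is a single admissible map $h_n\colon\F(H_n)\to\F(V_4)$ whose image is this line in every theory. The composition $w\circ h_n$ is a gluing map by Lemma~\ref{lem:normal}. It is nonzero exactly when $w(e_1+ne_2)=n\,w(e_2)$ is nonzero.
\end{proof}

\section{Separating the tau invariants}\label{sec:tau}

\subsection{Seifert surfaces}
Let $A(J,t)$ be the annulus with core $J$ and framing $t$. The positive Hopf band is the annulus with unknotted core and framing $-1$. We record two properties of the maps $\phi_S$, valid in every theory.
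\begin{enumerate}
\item[(S1)] If $S'\subset S$ consists of the disk and some of the bands, then $\phi_S$ factors through $\phi_{S'}$.
\item[(S2)] If $S^+$ is obtained from $S$ by plumbing a positive Hopf band, then $\phi_{S^+}\neq0$ if and only if $\phi_S\neq0$.
\end{enumerate}
For (S1), attach the $2$-handles for the other bands first. For (S2), recall that $M_{S^+}$ is $M_S$ with a contact $1$-handle attached, and that the $2$-handle for the new band cancels it; this is positive stabilization, as in \cite{BSinst}. Thus $\phi_{S^+}$ is the composition of $\phi_S$ with an isomorphism.

\begin{lemma}\label{lem:surface}
For every gluing map $\Phi\colon\F(H)\to\F(B)$, there is a Seifert surface $S$ of a knot such that, in every theory, $\Phi\neq0$ if and only if $\phi_S\neq0$.
\end{lemma}

\begin{proof}
Apply (C2), and let $M$ be the union of $H$ and the contact $1$-handles. Then $\Phi$ is an isomorphism followed by the map that attaches the $2$-handles to $M$. Write $S^3=B\cup B'$. The complement of $M$ in $S^3$ is $B'$ together with the $2$-handles, now viewed as $1$-handles on $B'$, and the suture runs along each of them twice. Thus $M=M_S$, where $S$ is an equatorial disk of $B'$ with one band for each handle, and the $2$-handle map is $\phi_S$. By (S2), we may plumb on positive Hopf bands until $\partial S$ is connected.
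\end{proof}

The next argument generalizes the one used for twist knots in \cite[Section~6]{GLW}.

\begin{proof}[Proof of Proposition~\ref{prop:seifert} in the gauge theories]
Let $g=g(S)$; the case $g=0$ is trivial. If $S$ does not have minimal genus, then $\tau(K)<g$. Also $M_S$ is not taut \cite{Gabai}, so $\phi_S=0$. Assume from now on that $S$ has minimal genus, and let $n$ be large and odd.

Let $L\subset\Int M_S$ consist of push-offs of the meridians of the $2g$ bands. It is a $0$-framed unlink in $S^3$, and surgery on it gives $Y'=\sharp^{2g}(S^1\times S^2)$. Let $K'$ and $S'$ be the images of $K$ and $S$. The meridians of the bands bound product disks in the exterior of $S'$, so $S'$ is a page of the open book on $Y'$ with trivial monodromy. In particular, the pair $(Y',S')$ depends only on $g$, and its exterior has homology of rank $1$.

The link $L$ is disjoint from $S$ and from a meridian of $K$. Hence surgery on $L$ preserves gradings and commutes with the contact $2$-handle maps, giving a commutative square
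\[
\begin{CD}
\Ftop(K) @>{A}>> \Ftop(K')\\
@V{C_{h,n}}VV @VV{C'_{h,n}}V\\
\F(B) @>{A'}>> \F(Y'\setminus\Int B^3).
\end{CD}
\]
The map $A'$ is injective, because its $4$-dimensional $2$-handles can be canceled by $3$-handles.

We claim that $A$ is identified with $\phi_S$. Decomposing $(S^3(K),\Gamma_n)$ along $S$ yields $M_S$. After reversing the orientation of $K$ if necessary, this gives an isomorphism $\Ftop(K)\cong\F(M_S)$; see \cite[Propositions~6.9 and~7.11]{KM} and \cite[Lemma~4.2]{LiKnot}. Recall how it arises. One chooses a closure $(Y,R)$ of the knot exterior in which $S$ extends to a closed surface. The same manifold $Y$, with the double curve sum of this surface and $R$, is a closure of $M_S$, and the two groups are the same summand of the Floer homology of $Y$. This construction, like the excision isomorphisms that compare different closures and bundles, leaves the interior of $M_S$ untouched. It therefore commutes with the cobordism map for surgery on $L$. On $M_S$, that cobordism map is by definition $\phi_S$, up to $1$-handle isomorphisms. This proves the claim, and shows that $\Ftop(K')$ has rank $1$.

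Now apply the square to the fiber surface of $T_{2,2g+1}$. By (T1), the composition $A'\circ C_{h,n}$ is nonzero. Hence $C'_{h,n}$ is nonzero, and so injective, on $\Ftop(K')$. This statement depends only on $(Y',S')$, so it holds for our original knot as well. Since $A'$ and $C'_{h,n}$ are both injective, $C_{h,n}$ is nonzero on $\Ftop(K)$ if and only if $\phi_S\neq0$. The proposition follows from (T1).
\end{proof}

\subsection{Genus-one knots}
\begin{lemma}\label{lem:annulus}
If $\phi_{A(J,0)}\neq0$, then $\tau(J)>0$. If $\tau(J)>0$, then $\phi_{A(J,t)}\neq0$ for $|t|\leq1$.
\end{lemma}

\begin{proof}[Proof in the gauge theories]
The exterior of $A(J,t)$ is $(S^3(J),\Gamma_{-t})$, and $\phi_{A(J,t)}=C_{h,-t}$. By (T2), this map is nonzero exactly when $t<2\tau(J)$.
\end{proof}

The Heegaard Floer cases of Proposition~\ref{prop:seifert} and Lemma~\ref{lem:annulus} are proved in Section~\ref{sec:HF}. The rest of this section applies to any theory in which these two statements hold.

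\begin{proof}[Proof of Proposition~\ref{prop:double}]
The mirror of $D(J)$ has the form $D(\mir J)$, and $|\tau(D(J))|\leq1$. It therefore suffices to show that $\tau(D(J))=1$ if and only if $\tau(J)>0$. Let $S$ be the defining genus-$1$ surface. If $\tau(D(J))=1$, then $\phi_S\neq0$ by Proposition~\ref{prop:seifert}. Hence $\phi_{A(J,0)}\neq0$ by (S1), and $\tau(J)>0$.

Conversely, suppose that $\tau(J)>0$. For $t=0,1$, let $S_t$ be the genus-$1$ plumbing of $A(J,t)$ with a positive Hopf band. By Lemma~\ref{lem:annulus}, (S2), and Proposition~\ref{prop:seifert}, we have $\tau(\partial S_t)=1$. So the boundary connected sum $\widehat S=S_0\mathbin{\natural}S_1$ has genus $2$, and $\tau(\partial\widehat S)=2$.

We now use a subsurface argument as in \cite{Liv}. Inside $\widehat S$, form the band sum of the core of the Hopf band in $S_0$ with the core of $A(J,1)$ in $S_1$. This curve has knot type $J$ and framing $-1+1=0$, and it meets the core of $A(J,0)$ once. A neighborhood of these two curves in $\widehat S$ is a copy of $S$. Its complement is a genus-$1$ cobordism from $D(J)$ to $\partial\widehat S$, so $\tau(D(J))\geq1$.
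\end{proof}

\subsection{Proof of the main theorems}
\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:fields}]
Let $p$ be a prime. Proposition~\ref{prop:char}, Lemma~\ref{lem:surface}, and Proposition~\ref{prop:seifert} give a knot $K_p$, with a Seifert surface of some genus $g$, such that
\[
\tau(K_p)=g\quad\text{if }\operatorname{char}k\neq p,\qquad\qquad\tau(K_p)<g\quad\text{if }\operatorname{char}k=p.
\]
Set $E_p=D(T_{2,2g+1}\mathbin{\sharp}\mir K_p)$. By Proposition~\ref{prop:double}, $\tau(E_p)$ is $1$ in characteristic $p$, and $0$ in all other characteristics.

Let $t$ be as in Theorem~\ref{thm:fields}, and let $N=\max|t|$. For $1\leq i\leq N$, let $t_i$ equal $\sgn t$ where $|t|\geq i$, and $0$ elsewhere. Let $J_i$ be a knot in the concordance class
\[
t_i(0)\,[T_{2,3}]+\sum_p\bigl(t_i(p)-t_i(0)\bigr)[E_p];
\]
the sum is finite. Then $\tau(J_i)=t_i(\operatorname{char}k)$. This value lies in $\{-1,0,1\}$, so it is also $\tau(D(J_i))$. The knot
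\[
K=D(J_1)\mathbin{\sharp}\dots\mathbin{\sharp}D(J_N)
\]
has Alexander polynomial $1$, genus at most $N$, and $\tau(K)=t(\operatorname{char}k)$ in every theory. Since $|\tau|\leq g_4$, we have $g(K)=g_4(K)=N$. This proves Theorem~\ref{thm:fields}, given Section~\ref{sec:HF}.

For Theorem~\ref{thm:main}, take $t(2)=b$, and $t=a$ in all other characteristics. The argument uses only the two gauge theories, and gives $\tauI(K)=a$, $\tauM(K)=b$, and $g(K)=g_4(K)=\max(|a|,|b|)$. The other equalities are \eqref{eq:GLW}.
\end{proof}

\section{Heegaard Floer theory over an arbitrary field}\label{sec:HF}

It remains to verify (G1), (G2), Proposition~\ref{prop:seifert}, and Lemma~\ref{lem:annulus} for sutured Floer homology over a field $k$. Much of the relevant literature works over $\Ftwo$, so we argue directly with Heegaard diagrams. Every manifold to which we apply these statements has $H_2=0$. There are thus no periodic domains, and the system of coherent orientations is unique up to equivalence.

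\subsection{Gluing maps and bypasses}
Honda, Kazez, and Mati\'c construct the gluing maps on the integral chain complexes, and prove their invariance and the identity and composition laws there \cite[Theorems~1.1 and~6.1, Proposition~6.2]{HKM}. These results are therefore available over $k$.

Their map adjoins to each generator the distinguished intersection points of a diagram compatible with the contact structure. Apply this to an invariant collar followed by contact handles. The collar contributes a quasi-isomorphism, so for a suitable diagram $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ of $M$ the handles act as follows; compare \cite[Section~3.3]{JZ} and \cite{LS}.
\begin{itemize}
\item A contact $1$-handle adds a band to $\Sigma$, and does not change the complex.
\item A contact $2$-handle along $\mu$ adds a band joining the two points of $\mu\cap\gamma$, together with a new $\alpha$-curve and a new $\beta$-curve. These follow the projections to $\Sigma$ of the two arcs of $\mu\setminus\gamma$, and cross once in the band, at a point $c$. The generators containing $c$ span a subcomplex, and the gluing map is its inclusion $\mathbf y\mapsto\mathbf y\cup\{c\}$.
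\end{itemize}
This gives (G1).

\begin{proof}[Proof of \textup{(G2)}; cf.~{\cite[Section~6]{EVZ}}]
The attaching arc of the bypass crosses the middle suture at a point $p$, which cuts it into arcs $\lambda_\pm\subset R_\pm(\gamma_0)$. Add to a diagram for $\gamma_0$ a band at the ends of $\lambda_-$, and an $\alpha$-curve running along $\lambda_-$ and over this band. The effect is to surger the sutures along $\lambda_-$. The same holds for $\lambda_+$ with a $\beta$-curve. To do both, we must separate the two arcs at $p$, and the two ways of doing so give $\gamma_1$ and $\gamma_2$.

The diagram obtained from the two contact handles of the bypass is of this form, for $\gamma_1$, with the point $c$ next to the boundary at $p$. Exchanging the feet of the two bands at $p$ removes $c$, and gives a diagram for $\gamma_2$. Three of the four quadrants at $c$ lie in regions that meet the boundary, so a domain between generators that do not contain $c$ misses all four. Hence the quotient by the image of the bypass chain map is the complex for $\gamma_2$.

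Let $\psi_i\colon\F(M,\gamma_i)\to\F(M,\gamma_{i+1})$ be the bypass maps, and let $d_i=\dim\F(M,\gamma_i)$, for $i\in\Z/3$. The long exact sequence gives $2\rk\psi_0=d_0+d_1-d_2$, and the same holds cyclically. Thus $\rk\psi_i+\rk\psi_{i+1}=d_{i+1}$. Two consecutive bypasses at a site form an overtwisted layer, so $\psi_{i+1}\circ\psi_i=0$. Exactness follows.
\end{proof}

\subsection{The Alexander filtration}
Recall that the generator of $\widehat{\mathrm{HF}}(-S^3)$ is represented in level $s$ of the Alexander filtration of $K\subset-S^3$ if and only if $s\geq-\tau(K)$.

\begin{proof}[Proof of Proposition~\ref{prop:seifert} in Heegaard Floer theory]
As before, we may assume that $S$ has minimal genus $g\geq1$. Take a diagram for $M_S$ with surface $\Sigma$, attach the $2g$ contact $2$-handles, and cap off with a disk containing a basepoint $z$. The new bands and the cap form a copy of $S$, so we obtain a diagram for $S^3$ on $\Sigma\cup_KS$. The $i$th pair of new curves meets $S$ in two copies of the cocore of the $i$th band of $S$, which cross at a point $c_i$. Writing $\mathbf c=\{c_1,\dots,c_{2g}\}$, the map $\phi_S$ is induced by $\mathbf y\mapsto\mathbf y\cup\mathbf c\in\widehat{\mathrm{CF}}(-S^3)$.

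Following Baldwin and Vela-Vick \cite{BV}, move $z$ onto $K$ and push the $\beta$-curves along $K$ by finger moves. Do this in a thin collar of $K$, away from $z$ and $\mathbf c$, until $K$ is the union of an arc that misses the $\alpha$-curves and an arc that misses the $\beta$-curves, with common endpoints $z$ and $w$. This does not change the induced map, and the result is a doubly pointed diagram for $K$.

For a domain from $\mathbf x$ to $\mathbf x'$ with $n_z=0$, the multiplicity $n_w$ is, up to sign, the intersection number of $K$ with the $\alpha$-part of the boundary. Since $K$ separates the surface,
\[
n_w=\pm\bigl(|\mathbf x'\cap S|-|\mathbf x\cap S|\bigr).
\]
Reversing the direction of the finger moves reverses the sign, so we may take it to be $+$. Only $2g$ of the $\alpha$-curves meet $S$. Hence the lowest level $G$ of the Alexander filtration is spanned by the generators $\mathbf y\cup\mathbf u$, where $\mathbf y$ is a generator for $M_S$ and $\mathbf u\subset S$ occupies all of the new curves.

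We claim that $\mathbf y\mapsto\mathbf y\cup\mathbf c$ is a quasi-isomorphism from the sutured complex $G_\Sigma$ of $M_S$ to $G$. Any two generators are joined by a unique domain with $n_z=0$, so the total multiplicity of domains along $K$ defines a filtration on $G$. The associated graded complex counts the domains that miss $K$. It is therefore $G_\Sigma\otimes G_S$, where $G_S$ is generated by the tuples $\mathbf u$ and depends only on the part of the diagram in $S$. It suffices to show that the homology of $G_S$ has rank $1$ and is generated by $\mathbf c$.

To see this, identify $S$ with the fiber of $T_{2,2g+1}$, and repeat the construction using a diagram with no curves for its product exterior. We obtain an open book diagram, in which $\mathbf c$ represents the nonzero contact class of the standard structure on $S^3$ \cite{HKMclass}. Push two fingers of each $\beta$-arc, one on either side, through $\Sigma$ into the region containing $z$. A nonnegative domain with $n_z=0$ between generators of $G$ has no corners in $\Sigma$. Its multiplicities in the two fingertips are thus opposite, and hence zero. The domain then has no $\beta$-boundary in $\Sigma$, and it vanishes on $\Sigma$ because the $\alpha$-arcs do not separate $\Sigma$. So $G=G_S$ in this example. The homology of $G$ contains the nonzero class of $\mathbf c$, and so it is the lowest nonzero knot Floer group of the torus knot, which has rank $1$. This proves the claim.

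Returning to $K$, both $\F(M_S)$ and the knot Floer group in Alexander grading $-g$ are nonzero over every field \cite[Theorems~1.4 and~1.5]{Ju08}. By the claim, $G$ is therefore the filtration level $-g$, and $\phi_S$ is the map induced by its inclusion into $\widehat{\mathrm{CF}}(-S^3)$. This map is nonzero exactly when $\tau(K)=g$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:annulus} in Heegaard Floer theory]
Form the diagram on $\Sigma\cup S$ as above for $S=A(J,t)$, without any finger moves. The two new arcs cross at $c$ and cut $S$ into three regions: one containing $z$, and two triangles, in which we place points $w$ and $w'$. Each component of $\partial S$ meets the $\alpha$-curves once and the $\beta$-curves once. Hence both $(z,w)$ and $(z,w')$ specify $J$, up to orientation. Let $\mathcal A$ and $\mathcal A'$ be the two Alexander gradings.

Let $G_0\subset\widehat{\mathrm{CF}}(-S^3)$ be the subcomplex of generators containing $c$, whose inclusion induces $\phi_S$, and let $G_1$ be the quotient. For a domain from $\mathbf x$ to $\mathbf x'$ with $n_z=0$, the corner relation at $c$ gives $n_w+n_{w'}=|\mathbf x'\cap\{c\}|-|\mathbf x\cap\{c\}|$. Hence there is a constant $\kappa$ such that
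\[
\mathcal A+\mathcal A'=\kappa-1\ \text{ on }G_0,\qquad\qquad\mathcal A+\mathcal A'=\kappa\ \text{ on }G_1,
\]
and the differentials of $G_0$ and $G_1$ preserve both gradings. The signed sum of $\mathcal A$ over all generators is the derivative at $1$ of the symmetrized Alexander polynomial, which is $0$. The same holds for $\mathcal A'$. Adding the two sums gives $\kappa=\chi(G_0)$. Up to sign, this is the Euler characteristic of $\F(M_S)$, which is the determinant of a presentation matrix of $H_1(M_S,R_-)\cong\Z/t$. Thus $|\kappa|=|t|$.

Suppose that $t=0$ and $\phi_S\neq0$. Then some homogeneous cycle in $G_0$ generates $\widehat{\mathrm{HF}}(-S^3)$. Both of its gradings are at least $-\tau(J)$, and their sum is $-1$. Hence $\tau(J)>0$.

Now suppose that $\tau(J)>0$ and $|t|\leq1$. The generator of $\widehat{\mathrm{HF}}(-S^3)$ has a representative with $\mathcal A\leq-1$, and another with $\mathcal A'\leq-1$. Its image in $H_*(G_1)$ is therefore supported where $\mathcal A+\mathcal A'\leq-2$. Since $\kappa\geq-1$, this image is zero. So the generator comes from $H_*(G_0)$, and $\phi_S\neq0$.
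\end{proof}

\end{document}
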